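\documentclass[12pt]{article}
\usepackage{a4,amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\HH}{\mathbb H}
\newcommand{\cH}{\mathcal H}
\newcommand{\cR}{\mathcal R}
\newcommand{\cW}{\mathcal W}
\newcommand{\Ga}{\Gamma}
\newcommand{\bs}{\backslash}
\newcommand{\tM}{\widetilde M}
\newcommand{\tP}{\widetilde P}
\DeclareMathOperator{\Spin}{Spin}
\DeclareMathOperator{\SU}{SU}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}

\begin{document}

\title{Dirac Operators and the Converse of\\ Sunada's Theorem}
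\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that two closed Riemannian manifolds are isospectral for all
natural elliptic operators if and only if they have the same Riemannian
universal cover and their fundamental groups are representation
equivalent in its isometry group. The metrics are only assumed to be
smooth, and it suffices to use twisted Dirac operators with potentials
affine in the curvature. In particular, these spectra determine every
simply connected closed manifold up to isometry. The same results hold
for spin manifolds. For nilmanifolds we obtain a necessary and
sufficient version of a criterion of Ammann and B\"ar.

The potentials cannot be omitted: there are closed 8-manifolds which
are isospectral for all twisted Dirac operators and for the Laplacians
on all tensor and spinor bundles, but whose closed geodesics have
different sets of lengths. Nor does any finite collection of bundles
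suffice.

\medskip
{\bf Mathematics Classification:} 58J53, 58J50, 53C27, 22E25
\end{abstract}

\setcounter{section}{-1}
\section{Introduction}

A closed Riemannian manifold carries many elliptic operators built from
the metric alone, such as the Laplacians on functions and forms and,
given a spin structure, the Dirac operator and its twists by tensor
bundles. One would like to know how much of the geometry all their
eigenvalues determine together. Two manifolds are called {\it strongly
isospectral} if no natural operator distinguishes them.

There is one known source of such pairs. If $\Ga\bs\tM$ and
$\Ga'\bs\tM$ have the same universal cover, with isometry group $G$,
and if $L^2(\Ga\bs G)$ and $L^2(\Ga'\bs G)$ are equivalent
representations of $G$, then the two manifolds are strongly
isospectral. This is Sunada's theorem \cite{sun}, in the form given to
it by DeTurck and Gordon \cite{dg} and B\'erard \cite{ber}. Ammann and
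B\"ar \cite[Theorem 5.1]{ab} proved a version for the Dirac operator on
nilmanifolds. They were asking to what extent the Dirac, Laplace and
length spectra determine the geometry of such a manifold, and how these
invariants depend on one another.

For a single operator Sunada's condition is far from necessary. Laplace
isospectral manifolds need not be locally isometric \cite{gor}, even if
they are simply connected \cite{sch}. The table lists the principal
cases in which a converse has been proved. Each time both manifolds
are assumed to belong to the class in question.

\begin{center}
\begin{tabular}{|l|l|c|}
\hline
spherical space forms & all natural operators & \cite{pe1}\\ \hline
hyperbolic manifolds & all natural operators & \cite{pe1}\\ \hline
flat manifolds & all natural operators & \cite{lau}\\ \hline
hyperbolic 2-orbifolds & Laplacian & \cite{dr}\\ \hline
finite quotients of one manifold & Laplacian & \cite{pe2}\\
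\quad with a generic invariant metric & & \\ \hline
deformations of 2-step nilmanifolds & Laplacian & \cite{op}\\ \hline
\end{tabular}
\end{center}

We prove the converse for all closed Riemannian manifolds and for all
closed Riemannian spin manifolds. Neither a common cover nor any
homogeneity, analyticity or genericity is assumed.

The first two sections review natural operators and representation
equivalence. Section 3 contains the main result
(Theorem \ref{main}): {\it strongly isospectral manifolds have
isometric universal covers and are representation equivalent.} It is
enough to know the dimensions of the kernels of the operators
$D^V+A(R)$, where $D^V$ is the Dirac operator twisted by a tensor
bundle and $A(R)$ is a natural endomorphism, affine in the curvature.
For real analytic metrics one could get the common cover from integrals
of scalar curvature invariants. Such local invariants do not control a
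smooth metric, and they see only the covolume of $\Ga$. Instead we
construct from the spectra a unitary operator between the function
spaces of the two frame bundles, and we read off both the cover and the
representation from this operator. The ingredients are a linearization
by matrix coefficients, of the kind used in operator algebras by
Haagerup and Thorbj{\o}rnsen \cite{ht}, Specht's trace criterion for
unitary equivalence, the Cartan--Ambrose--Hicks theorem, and the idea
of Mackey's imprimitivity theorem \cite{mac}. Connes \cite{con}
obtained a complete isometry invariant by adding to the Dirac spectrum
the relative position of the algebra of functions. Here only
eigenvalues are used.

In Section 4 we draw the consequences. A simply connected manifold, and
likewise a generic metric on any manifold, is determined up to isometry
(Corollary \ref{rigid}). If the isometry group of the universal cover
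is discrete, every strongly isospectral pair comes from Sunada's
original construction with finite groups (Corollary \ref{finite}).
Every strongly isospectral deformation is almost inner
(Corollary \ref{deform}), as in the examples of Gordon and Wilson
\cite{gw}. For nilmanifolds the criterion of Ammann and B\"ar becomes
necessary and sufficient once multiplicities are summed over the orbits
of the isometric automorphisms (Theorem \ref{nil}).

The last section shows that the family of operators cannot be cut down
in either of two obvious ways. Finitely many bundles never suffice
(Theorem \ref{fivedim}). Without the potentials one does not even
recover the set of lengths of closed geodesics, and adding all
operators $\nabla^*\nabla+A(R)$ does not help (Theorem \ref{eightdim}).
For comparison, the Laplace spectrum determines this set for generic
metrics \cite{cdv,dug}. Whether it always does is a long-standing
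question, see \cite[Problem 1]{sut}, and \cite{kv} for cancellations of
finite order in billiards. There are flat manifolds with different sets
of lengths which are isospectral on $p$-forms for some $p>0$ \cite{mr}
or for the Dirac operator \cite{mp}, but not on functions. Lauret,
Miatello and Rossetti \cite{lmr} found lens spaces which are isospectral
on all forms without being strongly isospectral.

\section{Review of Natural Operators}

We describe natural operators in terms of the frame bundle. General
references are \cite{kn} and \cite{lm}. Riemannian manifolds are
smooth, connected and of dimension $n\ge2$. Two settings will be
treated at the same time.

\begin{itemize}
\item In the {\it spin setting} $M$ is oriented, $P\to M$ is a spin
structure, $K=\Spin(n)$, and $S$ is the spinor module with Clifford
multiplication $\gamma$. Isometries and local isometries preserve the
orientation and come with a lift to $P$.
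\item In the {\it tensor setting} $M$ is any Riemannian manifold,
$P\to M$ is the orthonormal frame bundle, $K={\rm O}(n)$, and
$S=\Lambda^*\CC^n$ with $\gamma(v)=v\wedge{}-\iota_v$.
\end{itemize}

A $K$-module is a finite dimensional unitary representation of $K$. In
the spin setting it is {\it admissible} if $-1\in\Spin(n)$ acts by
$-\id$, and it is a {\it twisting module} if $-1$ acts by $\id$. We let
$\cH\subset L^2(P)$ be the space of odd functions,
$f(p\cdot(-1))=-f(p)$. In the tensor setting all parity conditions are
dropped, here and below: every module is both admissible and twisting,
and $\cH=L^2(P)$.

The $L^2$-sections of the bundle associated with $W$ are the
equivariant maps $\sigma:P\to W$. They form a Hilbert space $\cH_W$. By
the Peter--Weyl theorem
\begin{equation}\label{pw}
\cH=\bigoplus_W\cH_W\otimes W^*,\qquad
\sigma\otimes\alpha\mapsto\alpha\circ\sigma,
\end{equation}
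where $W$ runs through the irreducible admissible modules. On each
summand this map is isometric up to a factor depending only on $W$.

For $v\in\RR^n$ let $X_v$ be the standard horizontal vector field on
$P$. Its flow moves a frame by parallel transport along the geodesic
whose velocity has coordinates $v$. Write $X_i=X_{e_i}$, and let $Y_a$
be the vertical fields of an orthonormal basis of the Lie algebra of
$K$. Together they form a global frame of $P$, and we use the density
$\mu$ for which this frame has volume one. It is invariant under $K$.
It is also invariant under the flows of the $X_v$, because $[X_i,X_j]$
is vertical and $[X_i,Y_a]$ is horizontal. Hence
\begin{equation}\label{L}
L=-\sum_iX_i^2-\sum_aY_a^2
\end{equation}
is a formally self adjoint elliptic operator commuting with $K$.

A {\it word} is a finite sequence of letters $v\in\RR^n$ and $k\in K$.
Let $\cW$ be the set of words. If $M$ is complete, $v$ acts on $P$ by
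the time one flow of $X_v$, $k$ acts by the principal action, and a
word acts by composition. The words act transitively on $P$, and each
word has an inverse word.

The curvature tensor is an equivariant map $R:P\to\cR$ to the real
vector space of algebraic curvature tensors. A {\it potential} from $W$
to $W'$ is an equivariant affine map $A:\cR\to\Hom(W,W')$. It defines a
bundle map $A(R)$. For $W=W'$ we call $A$ {\it Hermitian} if its values
are. For a twisting module $V$ the {\it twisted Dirac operator} on
$\cH_{S\otimes V}$ is
$$
D^V=\sum_i(\gamma(e_i)\otimes\id)\,X_i .
$$

A {\it natural operator} on $W$ assigns to every manifold of the
setting a differential operator on the associated bundle, in a way
compatible with pull-back by local isometries. Two closed manifolds are
{\it strongly isospectral} if every natural, formally self adjoint,
elliptic operator of positive order on an admissible module has the
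same spectrum on both. Spectra are always counted with multiplicities.

\medskip\noindent
{\bf Example.} For Hermitian $A$ the operator $D^V+A(R)$ is natural,
self adjoint and elliptic. For $V=\CC$ and $A=0$ it is the classical
Dirac operator in the spin setting and $d+d^*$ in the tensor setting.
By the Weitzenb\"ock formulas, $(D^V)^2$ and the Hodge Laplacians are
of the form $\nabla^*\nabla+A(R)$.

\section{Review of Representation Equivalence}

Words in the letters $v$ describe broken geodesics with parallel
frames. The Cartan--Ambrose--Hicks theorem \cite[Chapter 1]{ce}
therefore reads as follows.

\begin{lemma}\label{cah}
Let $\tM$ and $\tM'$ be complete and simply connected, $p\in\tP$ and
$p'\in\tP'$. There is an isometry $\tM\to\tM'$ carrying $p$ to $p'$ if
and only if $R(wp)=R'(wp')$ for all $w\in\cW$.
\end{lemma}

In the spin setting note that the isometry provided by the theorem
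preserves the orientation. By simple connectivity it has two lifts, and
one of them carries $p$ to $p'$.

Let $M$ be closed, let $\tM$ be its universal cover, and let $G$ be the
isometry group of $\tM$. In the spin setting this means the group of
lifts, which contains the central element $-1$. The Lie group $G$ acts
freely and properly on $\tP$ and commutes with all words. Thus
$\tP\to Q:=G\bs\tP$ is a principal $G$-bundle. We have $P=\Ga\bs\tP$
for a discrete subgroup $\Ga\subset G$ isomorphic to $\pi_1(M)$, and
$P\to Q$ is a bundle with fiber $\Ga\bs G$. So $Q$ and $\Ga\bs G$ are
compact, and $G$ is unimodular. Let $r$ denote the right regular
representation of $G$ on the space $\cH(\Ga\bs G)$ of odd
$L^2$-functions on $\Ga\bs G$.

For a function $f$ on $P$ and $p\in\tP$ put $f_p(\Ga g)=f(\Ga gp)$.
Then
\begin{equation}\label{shift}
f_{gp}=r(g)f_p,\qquad (f\circ w)_p=f_{wp}.
\end{equation}
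In a local trivialization of $\tP\to Q$ the density $\mu$ is the
product of a fixed Haar measure and a smooth positive density $\nu$ on
$Q$. By unimodularity $\nu$ is independent of the trivialization. It
does not involve $\Ga$, and
\begin{equation}\label{fubini}
\int_P\varphi\,|f|^2\,d\mu=\int_Q\varphi\,\|f_p\|^2\,d\nu(Gp),
\qquad\varphi\in C(Q).
\end{equation}

We call $M$ and $M'$ {\it representation equivalent} if their universal
covers are isometric and, once the covers are identified,
$\cH(\Ga\bs G)$ and $\cH(\Ga'\bs G)$ are unitarily equivalent
representations of $G$. Another identification only replaces $\Ga'$ by
a conjugate. We include a proof of Sunada's theorem in this language.

\begin{lemma}[\cite{sun,dg,ber}]\label{sunada}
Representation equivalent manifolds are strongly isospectral.
\end{lemma}

\begin{proof}
By (\ref{shift}) and (\ref{fubini}), $f\mapsto(p\mapsto f_p)$
identifies $\cH$ with the space of $G$-equivariant maps
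$\tP\to\cH(\Ga\bs G)$ which are square integrable over $Q$. An
equivalence $u$ therefore defines a unitary operator $U:\cH\to\cH'$ by
$(Uf)_p=u(f_p)$. It commutes with all words and with multiplication by
$G$-invariant functions. Hence it commutes with the generators $X_i$
and $Y_a$, and so it preserves smoothness. A natural operator is
$G$-invariant on $\tM$. It is thus a sum of terms
$a\,X_{i_1}\cdots X_{i_k}$ with $G$-invariant coefficients
$a:\tP\to\End(W)$, and it is intertwined by $U\otimes\id_W$.
\end{proof}

\begin{lemma}\label{classes}
The conjugacy classes of $G$ which meet $\Ga$ are closed and form a
locally finite family. Let $M$ and $M'$ be representation equivalent
and let $g_0\in\Ga$. In the spin setting assume that $-g_0$ is not
conjugate to an element of $\Ga$. Then $g_0$ is conjugate in $G$ to an
element of $\Ga'$.
\end{lemma}

\begin{proof}
Write $G=\Ga C$ with $C$ compact. The sets
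$\{c^{-1}\delta c\mid c\in C\}$, $\delta\in\Ga$, are compact and form a
locally finite family. Each class meeting $\Ga$ is a union of such
sets, which proves the first assertion.

For $\varphi\in C_c^\infty(G)$ the operator $r(\varphi)$ on
$L^2(\Ga\bs G)$ has a smooth kernel, and its trace is
$$
t_\Ga(\varphi)=\int_{\Ga\bs G}\sum_{\delta\in\Ga}
\varphi(g^{-1}\delta g)\,dg .
$$
In the spin setting its trace on odd functions is
$\frac12(t_\Ga(\varphi)-t_\Ga(\varphi^-))$, where
$\varphi^-(g)=\varphi(-g)$. Suppose $g_0$ is not conjugate into $\Ga'$.
Choose $\varphi\ge0$ with $\varphi(g_0)>0$ which vanishes on all
classes meeting $\Ga'$ and, in the spin setting, on all classes meeting
$-\Ga$. The trace of $r(\varphi)$ is then positive on $\cH(\Ga\bs G)$
and nonpositive on $\cH(\Ga'\bs G)$, a contradiction.
\end{proof}

\section{The Converse of Sunada's Theorem}

\begin{theorem}\label{main}
Let $M$ and $M'$ be closed Riemannian $n$-manifolds, or closed
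Riemannian spin $n$-manifolds. In either setting the following are
equivalent.
\begin{enumerate}
\item[{\rm(1)}] For every twisting module $V$ and every Hermitian
potential $A$ on $S\otimes V$, the kernel of $D^V+A(R)$ has the same
dimension on $M$ and on $M'$.
\item[{\rm(2)}] $M$ and $M'$ are strongly isospectral.
\item[{\rm(3)}] The universal covers of $M$ and $M'$ are isometric, and
$M$ and $M'$ are representation equivalent.
\end{enumerate}
\end{theorem}

\begin{remark}
Some authors define strong isospectrality by means of strongly elliptic
operators only. This makes no difference, since $(D^V+A(R))^2$ is
strongly elliptic and has the same kernel as $D^V+A(R)$. We do not know
whether constant potentials would suffice in (1).
\end{remark}

Lemma \ref{sunada} shows that (3) implies (2), and (2) contains (1).
For the rest of this section we assume (1). Objects belonging to $M'$
carry a prime. Since $A-\lambda\id$ is again a potential, all operators
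$D^V+A(R)$ have the same spectrum on $M$ and $M'$.

The first step extracts noncommutative information from these spectra.
Let $E(V,\lambda)=\ker(D^V-\lambda)$.

\begin{lemma}\label{traces}
For $j\in\ZZ/m\ZZ$ let $V_j$ be a twisting module, let
$\lambda_j\in\RR$, let $\Pi_j$ be the orthogonal projection onto
$E(V_j,\lambda_j)$, and let $A_j$ be a potential from
$S\otimes V_{j+1}$ to $S\otimes V_j$. Then
$$
\tr\big(\Pi_1A_1(R)\,\Pi_2A_2(R)\cdots\Pi_mA_m(R)\,\Pi_1\big)
$$
has the same value on $M$ and on $M'$.
\end{lemma}

\begin{proof}
Put $V=V_1\oplus\dots\oplus V_m$ and
$T=\bigoplus_j(D^{V_j}-\lambda_j)$. Then $T$ is $D^V$ plus a constant
Hermitian potential, and $\Pi=\bigoplus_j\Pi_j$ projects onto $\ker T$.
Let $A$ be a Hermitian potential on $S\otimes V$. By first order
perturbation theory \cite[Chapters II and VII]{kato} the eigenvalues of
$T+sA(R)$ which tend to $0$ as $s\to0$ are $s\mu_i+o(s)$, where the
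$\mu_i$ are the eigenvalues of $\Pi A(R)\Pi$ on $\ker T$. As $T+sA(R)$
has the same spectrum on both manifolds,
\begin{equation}\label{power}
\tr\,(\Pi A(R)\Pi)^m=\tr\,(\Pi'A(R')\Pi')^m .
\end{equation}
Both sides are polynomials on the complex vector space of all
potentials on $S\otimes V$, and the Hermitian potentials are a real
form of this space. So (\ref{power}) holds for every potential. Take
the one with block $A_j$ in position $(j,j+1)$ and zeros elsewhere.
Then the left side of (\ref{power}) is $m$ times the trace in the
lemma.
\end{proof}

\begin{lemma}\label{UV}
There are unitary operators $U_V:\cH_{S\otimes V}\to\cH'_{S\otimes V}$
which intertwine the operators $D^V$ and satisfy
$$
U_{V_1}\,A(R)=A(R')\,U_{V_2}
$$
for every potential $A$ from $S\otimes V_2$ to $S\otimes V_1$.
\end{lemma}

\begin{proof}
We may let $V$ run through a set of modules containing every
isomorphism type. Let $I$ be the set of pairs $i=(V,\lambda)$, with
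eigenspaces $E_i$ and projections $\Pi_i$. The set $\mathcal U_i$ of
unitary maps $E_i\to E'_i$ is compact and nonempty. We look for
$(U_i)\in\prod_i\mathcal U_i$ with
\begin{equation}\label{blocks}
U_i\,\Pi_iA(R)\Pi_k=\Pi'_iA(R')\Pi'_k\,U_k\quad\mbox{on }E_k
\end{equation}
for all $i,k\in I$ and all potentials $A$ between the corresponding
modules.

Let $I_0\subset I$ be finite. Regard the operators $\Pi_iA(R)\Pi_k$,
$i,k\in I_0$, as endomorphisms of the finite dimensional space
$\bigoplus_{i\in I_0}E_i$. This family is closed under adjoints and
contains the projections onto the summands. A product of its members
has trace zero unless the indices match cyclically. By Lemma
\ref{traces} every product therefore has the same trace as its
counterpart on $M'$. Finite dimensional $*$-representations with equal
characters are unitarily equivalent (Specht's criterion, see
\cite{wie}). The resulting unitary map respects the summands, so it
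solves (\ref{blocks}) for $i,k\in I_0$.

The conditions (\ref{blocks}) are closed. By compactness of
$\prod_i\mathcal U_i$ they have a common solution. Put
$U_V=\bigoplus_\lambda U_{(V,\lambda)}$. The operators $A(R)$ are
bounded, so (\ref{blocks}) gives the assertion.
\end{proof}

Next we assemble these operators on the frame bundle.

\begin{lemma}\label{U}
There is a unitary operator $U:\cH\to\cH'$ which maps the smooth
functions onto the smooth functions and satisfies
$$
U(f\circ w)=(Uf)\circ w,\qquad
U\big((\xi\circ R)f\big)=(\xi\circ R')\,Uf
$$
for all words $w$ and all linear forms $\xi$ on $\cR$.
\end{lemma}

\begin{proof}
If $W$ is admissible, then $S^*\otimes W$ is a twisting module, and
$$
a_W:W\to\End(S)\otimes W=S\otimes(S^*\otimes W),\qquad
x\mapsto(\dim S)^{-1/2}\,\id_S\otimes x,
$$
is an equivariant isometric embedding. Equivariant linear maps are
constant potentials. Hence $U_{S^*\otimes W}$ commutes with
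$a_Wa_W^*$, and $U^W:=a_W^*U_{S^*\otimes W}\,a_W$ is a unitary map
$\cH_W\to\cH'_W$. For every equivariant $j:W\to S\otimes V$ we have
\begin{equation}\label{natural}
U_V\,j=U_V\,(ja_W^*)\,a_W=ja_W^*\,U_{S^*\otimes W}\,a_W=j\,U^W .
\end{equation}
Using (\ref{pw}) define $U=\bigoplus_WU^W\otimes\id_{W^*}$. This
operator is unitary and commutes with $K$. Decomposing $S\otimes V$
into irreducible modules, we see from (\ref{natural}) that $U_V$ acts
on a section by applying $U$ to each of its components.

Since $U_V$ intertwines the elliptic operators $D^V$, it maps the
smooth sections onto the smooth sections. The components of these
sections, for all $V$, span the space $\cH^0\subset\cH$ of smooth
$K$-finite functions. Thus $U\cH^0=\cH'^{\,0}$.

The formula $A(R)x=x\otimes R$ defines a potential from $S\otimes V$ to
$S\otimes(V\otimes_\RR\cR)$. Lemma \ref{UV} for this potential says
that $U$ intertwines multiplication by $\xi\circ R$ and by
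$\xi\circ R'$ on $\cH^0$, hence on $\cH$.

We now recover the covariant derivative from a Dirac operator. Let
$W=S\otimes V$ and define the equivariant map
$$
b:\End(S)\otimes W\to W\otimes\CC^n,\qquad
b(F\otimes x)=-(\dim S)^{-1/2}\sum_k\tr(\gamma(e_k)F)\;x\otimes e_k .
$$
As $\tr(\gamma(e_k)\gamma(e_i))=-\delta_{ik}\dim S$, we have
$$
b\,D^{S^*\otimes W}a_W\,\sigma=\sum_iX_i\sigma\otimes e_i
$$
for smooth $\sigma\in\cH_W$. All three factors on the left are
intertwined by the operators of Lemma \ref{UV}. Hence $UX_i=X'_iU$ on
$\cH^0$. By equivariance $UY_a=Y'_aU$ on $\cH^0$ as well.

The eigenspaces in $\cH$ of the operator $L$ in (\ref{L}) are finite
dimensional and $K$-invariant, so they lie in $\cH^0$. Therefore $U$
maps them onto the corresponding eigenspaces of $L'$. The $C^\infty$
topology is given by the norms $\|(1+L)^kf\|$. It follows that $U$ is a
homeomorphism between the spaces of smooth functions in $\cH$ and
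$\cH'$, and that $UX_v=X'_vU$ on them. If $\phi_t$ and $\phi'_t$ are
the flows of $X_v$ and $X'_v$ and $f$ is smooth, then
$t\mapsto(U(f\circ\phi_t))\circ\phi'_{-t}$ has derivative zero. So $U$
commutes with all letters, and hence with all words.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
We first find the common cover. Let $\mathcal B\subset\cR$ be a closed
ball containing the values of $R$ and $R'$. Give $\mathcal B^\cW$ the
product topology and consider the continuous map
$$
\Phi:P\to\mathcal B^\cW,\qquad\Phi(p)=(R(wp))_{w\in\cW},
$$
and the analogous map $\Phi'$ on $P'$. By Lemma \ref{U}, $U$
intertwines multiplication by $\xi\circ R\circ w$ and by
$\xi\circ R'\circ w$. By the Stone--Weierstrass theorem
\begin{equation}\label{mult}
U\big((\psi\circ\Phi)f\big)=(\psi\circ\Phi')\,Uf
\qquad\mbox{for all }\psi\in C(\mathcal B^\cW),\ f\in\cH .
\end{equation}
In particular $\psi\circ\Phi=0$ if and only if $\psi\circ\Phi'=0$. By
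Urysohn's lemma the compact sets $\Phi(P)$ and $\Phi'(P')$ coincide.
Choose frames with the same image and lift them to the universal
covers. Lemma \ref{cah} then gives an isometry of the covers, by which
we identify them.

Now $P=\Ga\bs\tP$ and $P'=\Ga'\bs\tP$, and $\Phi$ and $\Phi'$ lift to
the same map on $\tP$. By Lemma \ref{cah} again, the fibers of this map
are exactly the $G$-orbits. It therefore embeds the compact space $Q$
in $\mathcal B^\cW$. By (\ref{mult}) and Tietze's theorem $U$ commutes
with multiplication by every $\varphi\in C(Q)$. For smooth $f\in\cH$
equation (\ref{fubini}) yields
$$
\int_Q\varphi\,\|f_p\|^2\,d\nu=\int_Q\varphi\,\|(Uf)_p\|^2\,d\nu
\qquad\mbox{for all }\varphi\in C(Q).
$$
Both norms are continuous in $p$, so $\|f_p\|=\|(Uf)_p\|$ for every
$p\in\tP$.

Fix $p$. The map $\Ga g\mapsto\Ga gp$ embeds $\Ga\bs G$ as a fiber of
$P\to Q$. Hence every smooth odd function on $\Ga\bs G$ is of the form
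$f_p$ with $f\in\cH$ smooth, and similarly for $\Ga'$. Consequently
$$
u(f_p):=(Uf)_p
$$
is a well defined linear isometry with dense domain and dense range. It
extends to a unitary operator $u:\cH(\Ga\bs G)\to\cH(\Ga'\bs G)$.

Let $g\in G$. The words act transitively on $\tP$, so $gp=wp$ for some
word $w$. By (\ref{shift}) and Lemma \ref{U},
$$
u(r(g)f_p)=u\big((f\circ w)_p\big)=\big((Uf)\circ w\big)_p
=r(g)(Uf)_p=r(g)\,u(f_p).
$$
Thus $u$ is an equivalence of representations, and (3) holds.
\end{proof}

\section{Rigidity, Deformations and Nilmanifolds}

\begin{corollary}\label{rigid}
Let $M$ be closed. Suppose that $M$ is simply connected, or that every
isometry of its universal cover is a deck transformation. If $M$ and
$M'$ satisfy condition {\rm(1)} of Theorem \ref{main}, in either
setting, then they are isometric.
\end{corollary}

\begin{proof}
The universal covers are isometric. In the first case $M$ is therefore
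a Riemannian covering of $M'$, and in the second $M'$ is a Riemannian
covering of $M$. By Weyl's law the volumes agree, so the covering has
degree one.
\end{proof}

The second hypothesis, which refers to isometries in the ordinary
sense, holds for a residual set of metrics on every closed manifold of
dimension at least two \cite{sun}.

\begin{corollary}\label{finite}
Let $M$ and $M'$ be strongly isospectral in the tensor setting. Then
their closed geodesics have the same set of lengths. If $G$ is
discrete, there are a closed manifold $\widehat M$, a finite group $F$
of isometries of $\widehat M$, and freely acting subgroups
$H,H'\subset F$ which meet each conjugacy class of $F$ in equally many
elements, such that $M=H\bs\widehat M$ and $M'=H'\bs\widehat M$.
\end{corollary}

\begin{proof}
The lengths of the closed geodesics of $M$ are the speeds of the
nonconstant geodesics $c$ of $\tM$ with $c(t+1)=g_0c(t)$ for some
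$g_0\in\Ga$. They depend only on which conjugacy classes of $G$ meet
$\Ga$, so Lemma \ref{classes} applies. If $G$ is discrete, then $\Ga$
and $\Ga'$ have finite index and both contain a normal subgroup $\Ga_0$
of $G$ of finite index. Put $\widehat M=\Ga_0\bs\tM$, $F=G/\Ga_0$,
$H=\Ga/\Ga_0$ and $H'=\Ga'/\Ga_0$. The permutation representations of
$F$ on $H\bs F$ and $H'\bs F$ are equivalent, and equality of their
characters is the stated condition.
\end{proof}

By a theorem of Eberlein \cite{eb}, $G$ is discrete whenever $M$ has
negative curvature and is not locally symmetric.

\begin{corollary}\label{deform}
Let $g_s$, $s\in[0,1]$, be a continuous family of metrics on a closed
manifold $M$ which are strongly isospectral in the tensor setting.
Write $(M,g_0)=\Ga\bs\tM$. Then $(M,g_s)$ is isometric to
$\rho_s(\Ga)\bs\tM$, where $\rho_s:\Ga\to G$ is an injective
homomorphism which is almost inner: $\rho_s(\delta)$ is conjugate in
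$G$ to $\delta$ for every $\delta\in\Ga$.
\end{corollary}

\begin{proof}
Theorem \ref{main} provides isometries
$\phi_s:(\tM,g_s)\to(\tM,g_0)$. After composing with elements of $\Ga$
we may assume that they map a base point into a fixed compact set. Put
$\rho_s(\delta)=\phi_s\delta\phi_s^{-1}$. Its conjugacy class does not
depend on the choice of $\phi_s$, and it meets $\Ga$ by Lemma
\ref{classes}. Let $s_j\to s$. By the Arzel\`a--Ascoli theorem a
subsequence of the $\phi_{s_j}$ converges, together with the inverses,
to an isometry $(\tM,g_s)\to(\tM,g_0)$. Along this subsequence
$\rho_{s_j}(\delta)$ converges to a conjugate of $\rho_s(\delta)$. The
classes meeting $\Ga$ are closed and locally finite, so
$\rho_{s_j}(\delta)$ is eventually conjugate to $\rho_s(\delta)$. Thus
the class of $\rho_s(\delta)$ is locally constant in $s$, and for $s=0$
it contains $\delta$.
\end{proof}

We turn to Riemannian nilmanifolds $\Ga\bs N$. Here $N$ is a simply
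connected nilpotent Lie group with a left invariant metric and an
orientation, and $\Ga$ is a lattice. A spin structure is given by a
homomorphism $\varepsilon:\Ga\to\{\pm1\}$. As in \cite[Section 5]{ab}
let $L^2_\varepsilon(\Ga\bs N)$ consist of the functions with
$f(\delta x)=\varepsilon(\delta)f(x)$. Let $m_{\Ga,\varepsilon}(\pi)$
be the multiplicity in this space of the irreducible unitary
representation $\pi\in\widehat N$. The compact group $C$ of orientation
preserving isometric automorphisms of $N$ acts on $\widehat N$.

\begin{theorem}\label{nil}
The spin nilmanifolds $(\Ga\bs N,\varepsilon)$ and
$(\Ga'\bs N',\varepsilon')$ are strongly isospectral if and only if
$N'$ can be identified with $N$, by an orientation preserving isometric
isomorphism, and
$$
\sum_{\pi\in\mathcal O}m_{\Ga,\varepsilon}(\pi)
=\sum_{\pi\in\mathcal O}m_{\Ga',\varepsilon'}(\pi)
\qquad\mbox{for every $C$-orbit }\mathcal O\subset\widehat N .
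$$
The same holds in the tensor setting, with
$\varepsilon\equiv\varepsilon'\equiv1$ and orientations ignored. In
that setting every closed manifold strongly isospectral to a Riemannian
nilmanifold is itself one.
\end{theorem}

\begin{proof}
An isometry $N\to N'$ preserving the identity element is a group
isomorphism \cite{wil}. By Theorem \ref{main} we may therefore assume
$N=N'$, and $G=N\rtimes\widetilde C$, where $\widetilde C$ is the
preimage of $C$ in $\Spin(n)$. The lattice is embedded by
$\delta\mapsto(\delta,\varepsilon(\delta))$. Let $I(\pi)$ be the
representation of $G$ induced from the representation
$\pi\otimes{\rm sgn}$ of the normal subgroup $N\times\{\pm1\}$.
Induction in stages gives
$$
\cH(\Ga\bs G)=\bigoplus_\pi m_{\Ga,\varepsilon}(\pi)\,I(\pi).
$$
Up to equivalence $I(\pi)$ depends only on the $C$-orbit of $\pi$. Its
restriction to $N$ is a direct integral over this orbit. Since $N$ is
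of type I, the representations belonging to different orbits are
disjoint \cite{mac}. An equivalence between $\cH(\Ga\bs G)$ and
$\cH(\Ga'\bs G)$ thus matches the parts belonging to each orbit. Both
spaces are discrete sums with finite multiplicities, because the
quotients are compact. Hence these parts are equivalent exactly when
they consist of the same number of copies of $I(\pi)$.

In the tensor setting the proof is the same with $G=N\rtimes C$. The
last assertion follows from Lemma \ref{classes}: every element of
$\Ga'$ is conjugate into $\Ga$, and so lies in the normal subgroup $N$.
\end{proof}

\noindent
{\bf Examples:}
\begin{itemize}
\item If $C$ is trivial, the condition is precisely the hypothesis of
\cite[Theorem 5.1]{ab}. In general the sum over orbits is needed. For
$N=\RR^n$ the individual multiplicities determine the lattice, whereas
Milnor's tori \cite{mil} satisfy the condition of Theorem \ref{nil}.
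\item By the proof of \cite[Theorem 5.6]{ab}, Gornet's deformations
with nonprojectable spin structures are strongly isospectral in the
spin setting. They are not isospectral on 1-forms, so the two settings
give different equivalence relations.
\end{itemize}

\section{Flat Sphere Bundles and the Length Spectrum}

We now show that condition (1) of Theorem \ref{main} needs both the
potentials and infinitely many bundles.

\begin{theorem}\label{eightdim}
There are closed 8-dimensional Riemannian spin manifolds $M$ and $M'$
with the same universal cover such that
\begin{enumerate}
\item[{\rm1.}] $\nabla^*\nabla+A(R)$ has the same spectrum on both, for
every $\Spin(8)$-module and every Hermitian potential $A$; in
particular they are isospectral on functions and on all forms,
\item[{\rm2.}] every twisted Dirac operator $D^V$, in either setting,
has the same spectrum on both,
\item[{\rm3.}] some closed geodesic of $M$ has a length which no closed
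geodesic of $M'$ has,
\item[{\rm4.}] they are not representation equivalent in either
setting.
\end{enumerate}
\end{theorem}

\begin{theorem}\label{fivedim}
Let finitely many $\Spin(5)$-modules be given. There are closed
5-dimensional Riemannian spin manifolds which are isospectral for all
natural self adjoint elliptic operators on all direct sums of copies of
these modules, and which are not representation equivalent in either
setting.
\end{theorem}

Both pairs are flat bundles over hyperbolic surfaces. Their fiber is
$Y=(S^3)^m$, $m=1,2$, with all factors round of the same radius. As in
Pesce's notion of relative equivalence \cite{pe3}, the point is that
the operators in question test only some of the characters of the
isometry group.

The group $\Spin(4)=\SU(2)\times\SU(2)$ acts on $S^3$ and on its spin
structure. Put
$$
g(\alpha,\beta)=\big({\rm diag}(e^{i\varphi},e^{-i\varphi}),\,
{\rm diag}(e^{i\psi},e^{-i\psi})\big),\qquad
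\varphi=\frac{\alpha+\beta}2,\quad\psi=\frac{\alpha-\beta}2 .
$$
This element rotates two orthogonal planes of $\RR^4$ by the angles
$\alpha$ and $\beta$, and it is conjugate to its inverse. The
$m$-tuples of such elements form a maximal torus $T\subset\Spin(4)^m$.
Let $\chi(g_1,g_2)=\tr g_1+\tr g_2$, so that
$\chi(g(\alpha,\beta))=4\cos\frac\alpha2\cos\frac\beta2$. On
$\Spin(4)^m$ let $\chi$ be the product over the factors.

The construction starts from an integer $q\ge2$ and two lists
$s_1,\dots,s_d$ and $s'_1,\dots,s'_d$ of elements of $T$ whose $q$-th
powers are trivial. Let $H=(\ZZ/q\ZZ)^{2d}$ with basis
$h_1,\dots,h_d,h'_1,\dots,h'_d$. Let $\tau$ be the automorphism
exchanging $h_i$ and $h'_i$, and define $\rho:H\to T$ by
$\rho(h_i)=s_i$, $\rho(h'_i)=s'_i$. Below, $k$ runs through the units
modulo $q$.

\begin{lemma}\label{perm}
There are a finite group $F$ and an embedding $\iota:H\to F$ such that
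$F$ is generated by $\iota(h_1)$ and two more elements, and
\begin{enumerate}
\item[{\rm(a)}] $\iota(h)$ is conjugate to $\iota(kh_1)$ if and only if
$h\in\{kh_1,\dots,kh_d\}$,
\item[{\rm(b)}] $\iota(kh'_1),\dots,\iota(kh'_d)$ are conjugate to each
other,
\item[{\rm(c)}] $\iota(h)$ is conjugate to $\iota(\tau h)$ unless $h$
is of the form $kh_i$ or $kh'_i$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\mathcal S$ be the set of all $kh_i$. By M\"obius inversion its
indicator function $1_{\mathcal S}$ is an integer combination of the
functions $1_Z$, where $Z$ runs through the cyclic subgroups of $H$.
For a large integer $c$ the function $\eta=1_{\mathcal S}+c\sum_Z1_Z$
is such a combination with all coefficients positive. The permutation
character of $H/Z$ is $[H:Z]\,1_Z$. Hence $|H|\,\eta$ is the character
of an action of $H$ on a finite set $\Omega$, which is faithful because
$Z=0$ occurs.

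The cycle type of $h$ on $\Omega$ determines, and is determined by, the
numbers $\eta(jh)$, $j\ge1$. The sum $\sum_Z1_Z(h)$ depends only on the
order of $h$, since the automorphisms of $H$ act transitively on the
elements of a given order. Moreover $jh\in\mathcal S$ if and only if
$h\in\mathcal S$ and $j$ is a unit. So two elements have the same cycle
type exactly if they have the same order and both or neither lie in
$\mathcal S$. Take $F={\rm Sym}(\Omega)\times\ZZ/q\ZZ$, and let the
second component of $\iota(h)$ be the sum of the coordinates of $h$.
\end{proof}

Put $\iota'=\iota\circ\tau$. Call a function $\zeta$ on $T$
{\it balanced} if
$$
\sum_i\zeta(s_i^k)=\sum_i\zeta(s_i'^{\,k})\qquad\mbox{for all units }k.
$$
For a class function $f$ on $F$ and balanced $\zeta$, Lemma \ref{perm}
gives
\begin{equation}\label{average}
\begin{split}
&\sum_{h\in H}\big(f(\iota h)-f(\iota'h)\big)\,\zeta(\rho h)\\
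&\qquad=\sum_k\big(f(\iota(kh_1))-f(\iota(kh'_1))\big)
\sum_i\big(\zeta(s_i^k)-\zeta(s_i'^{\,k})\big)=0 .
\end{split}
\end{equation}

Choose a closed hyperbolic surface $B_0$ of genus 3 whose shortest
closed geodesic is unique up to orientation, simple and nonseparating.
For instance, give the curves of a pants decomposition distinct lengths
less than 1, the least one belonging to a nonseparating curve. All
other primitive closed geodesics are then longer than 1
\cite[Chapter 4]{bus}. Fix a spin structure, that is, a lift of
$\pi_1(B_0)$ to $\SL(2,\RR)$. Let $\delta_0\in\pi_1(B_0)$ represent the
shortest geodesic and let $\ell$ be its length. The group $\pi_1(B_0)$
maps onto a free group of rank 3 with $\delta_0$ going to a free
generator. So there is an epimorphism $\vartheta:\pi_1(B_0)\to F$ with
$\vartheta(\delta_0)=\iota(h_1)$. Its kernel defines a closed spin
surface $B$ with a free action of $F$.

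Let $M$ and $M'$ be the quotients of $B\times Y$ by the free actions
$(\iota,\rho)$ and $(\iota',\rho)$ of $H$. They are closed spin
manifolds with universal cover $\HH^2\times Y$.

\begin{lemma}\label{noneq}
Suppose that $\chi(s_i)>0$ for all $i$, and that $s_1$ is not conjugate
to any $s'_i$ in the full isometry group of $Y$. Then $M$ and $M'$ are
not representation equivalent in either setting.
\end{lemma}

\begin{proof}
The group $\Ga$ consists of the images in $G$ of the pairs
$(\delta,\rho h)$ with $\vartheta(\delta)=\iota(h)$. If $\delta$ has
translation length $\ell$, it is conjugate to $\delta_0^{\pm1}$ in
$\pi_1(B_0)$. Lemma \ref{perm}(a) then shows that
\begin{equation}\label{short}
\rho h=s_i^{\pm1}\mbox{ in the case of }\Ga,\qquad
\rho h=s_i'^{\,\pm1}\mbox{ in the case of }\Ga',
\end{equation}
for some $i$. Isometries of $\HH^2\times Y$ preserve the two factors.
Hence $g_0=(\delta_0,s_1)\in\Ga$ is not conjugate to an element of
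$\Ga'$. In the tensor setting Lemma \ref{classes} completes the proof.

In the spin setting we must also see that $-g_0$ is not conjugate into
$\Ga$. The identity component of $G$ is the quotient of
$\SL(2,\RR)\times\Spin(4)^m$ by the tuples of signs with product one.
On it $\kappa(\delta,g)=\tr\delta\cdot\chi(g)$ is well defined and odd.
It is invariant under conjugation by $G$. Indeed, $G$ acts on
$\SL(2,\RR)$ by conjugation with real matrices, and on $\Spin(4)^m$ by
automorphisms permuting the $m$ factors, and all automorphisms of
$\Spin(4)$ preserve $\chi$. By (\ref{short}), $\kappa$ has the sign of
$\tr\delta_0\ne0$ on all elements of $\Ga$ whose first component has
translation length $\ell$. So none of them is conjugate to $-g_0$.
\end{proof}

It remains to find suitable lists. Let $E_{a,b}$ be the
$\Spin(4)$-module which is the exterior tensor product of the
irreducible $\SU(2)$-modules of dimensions $a+b$ and $a-b$. If
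$\cos\alpha\ne\cos\beta$, its character at $g(\alpha,\beta)$ is
\begin{equation}\label{char}
\frac{\sin(a+b)\varphi\;\sin(a-b)\psi}{\sin\varphi\;\sin\psi}
=\frac{\cos(a\alpha+b\beta)-\cos(a\beta+b\alpha)}
{\cos\alpha-\cos\beta}.
\end{equation}
For $j=0,\frac12,1,\dots$ consider the bundle on the unit sphere
$S^3=\Spin(4)/\Spin(3)$ associated with the irreducible
$\Spin(3)$-module of dimension $2j+1$. By Frobenius reciprocity and the
Clebsch--Gordan rule its $L^2$-sections decompose as
\begin{equation}\label{branch}
\bigoplus E_{a,b},\qquad a,b\in j+\ZZ,\quad|b|\le j<a .
\end{equation}
On a symmetric space $\nabla^*\nabla$ is the difference of the two
Casimir operators. Here it acts on $E_{a,b}$ by $a^2+b^2-1-j(j+1)$.
Fix $t>0$ and let $Z_j(\alpha,\beta)$ be the trace of
$g(\alpha,\beta)\,e^{-t\nabla^*\nabla}$ on (\ref{branch}).

\begin{lemma}\label{pluecker}
Let $\alpha_1,\dots,\alpha_4$ have distinct cosines, and define
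$\omega_j\in\Lambda^2\RR^4$ by
$(\omega_j)_{\mu\nu}=(\cos\alpha_\mu-\cos\alpha_\nu)\,
Z_j(\alpha_\mu,\alpha_\nu)$. If $j-j'\in\ZZ$, then
$\omega_j\wedge\omega_{j'}=0$.
\end{lemma}

\begin{proof}
Put $\theta(\alpha)=\sum_{a\in j+\ZZ}e^{-ta^2}\cos a\alpha$, and let
$\theta_j(\alpha)$ be the part of this sum with $|a|\le j$. The part
with $a>j$ is $\frac12(\theta-\theta_j)$. Insert (\ref{char}) into
(\ref{branch}). The terms odd in $b$ cancel, and we obtain
$$
(\cos\alpha-\cos\beta)\,Z_j(\alpha,\beta)
=\tfrac12e^{t(j^2+j+1)}
\big(\theta(\alpha)\theta_j(\beta)-\theta(\beta)\theta_j(\alpha)\big).
$$
The function $\theta$ depends only on $j$ modulo $\ZZ$. So both
$\omega_j$ and $\omega_{j'}$ have the vector
$(\theta(\alpha_\mu))_\mu$ as a factor.
\end{proof}

\begin{proof}[Proof of Theorem \ref{eightdim}]
Take $m=2$, $q=24$, and
$(\alpha_1,\dots,\alpha_4)=(0,\frac\pi3,\frac\pi2,\frac{2\pi}3)$. Write
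$[12|34]$ for $(g(\alpha_1,\alpha_2),g(\alpha_3,\alpha_4))\in T$, and
similarly for other indices. The lists have length $d=8$:
$$
\begin{array}{ll}
s_i: & s_1=[12|34],\ s_2=[34|12],\mbox{ and three copies each of }
[14|23],\ [23|14];\\
s'_i: & \mbox{four copies each of }[13|24],\ [24|13].
\end{array}
$$
For every unit $k$ the numbers $x_\mu=\cos k\alpha_\mu$ are
$1,\frac12,0,-\frac12$. Thus
$$
(x_1-x_2)(x_3-x_4)=\tfrac14,\quad(x_1-x_4)(x_2-x_3)=\tfrac34,\quad
(x_1-x_3)(x_2-x_4)=1 .
$$
The equation $\omega\wedge\omega'=0$ reads
$$
\omega_{12}\omega'_{34}+\omega_{34}\omega'_{12}
+\omega_{14}\omega'_{23}+\omega_{23}\omega'_{14}
=\omega_{13}\omega'_{24}+\omega_{24}\omega'_{13}.
$$
Hence Lemma \ref{pluecker}, applied to the angles $k\alpha_\mu$, says
that $Z_j\otimes Z_{j'}$ is balanced whenever $j-j'\in\ZZ$.

To show 1, note that the structure group of $M$ and $M'$ reduces,
together with the connection, to
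$K_0=\Spin(2)\times\Spin(3)\times\Spin(3)$. On the reduced bundles $R$
is the same constant, so $A(R)$ is a constant Hermitian endomorphism
commuting with $K_0$. Decompose its eigenspaces into irreducible
$K_0$-modules. It suffices to treat $\nabla^*\nabla$ on one of these.
Such a module is the tensor product of a character of $\Spin(2)$ and
$\Spin(3)$-modules of dimensions $2j+1$ and $2j'+1$. Here $j-j'\in\ZZ$,
because $(1,-1,-1)\in K_0$ maps to the identity of $\Spin(8)$. Sections
over $M$ are $H$-invariant sections over $B\times Y$. So the heat trace
on $M$ is
$$
\frac1{|H|}\sum_{h\in H}f(\iota h)\,(Z_j\otimes Z_{j'})(\rho h),
$$
where the class function $f$ is the equivariant heat trace on $B$, and
the time in $Z_j$ and $Z_{j'}$ is divided by the squared radius. By
(\ref{average}) this equals the heat trace on $M'$.

Assertion 2 follows from 1. Indeed, $(D^V)^2$ is of the form
$\nabla^*\nabla+A(R)$, and the spectrum of $D^V$ is symmetric because
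$S$ is $\ZZ/2\ZZ$-graded in even dimensions.

For 3, observe that the geodesics $c$ of the unit sphere with
$c(t+1)=g(\alpha,\beta)c(t)$, constant ones included, have as speeds
exactly the nonnegative numbers in $\{\pm\alpha,\pm\beta\}+2\pi\ZZ$.
On the product of two unit spheres $s_1$ therefore translates a
geodesic of speed $\frac\pi2$, with components of speeds $0$ and
$\frac\pi2$. No $s_i'^{\,\pm1}$ does so, since
$x^2+y^2=\frac{\pi^2}4$ has no solution with
$$
x\in\{0,\pm\tfrac\pi2\}+2\pi\ZZ,\qquad
y\in\{\pm\tfrac\pi3,\pm\tfrac{2\pi}3\}+2\pi\ZZ .
$$
Let $\varrho$ be the radius of the spheres. The squared length of a
closed geodesic of $M$ or $M'$ has the form
$\ell_B^2+\varrho^2\ell_Y^2$. Here $\ell_B$ and $\ell_Y$ are the speeds
of its components in $\HH^2$ and in the product of unit spheres, and
they lie in countable sets independent of $\varrho$. Choose $\varrho$
outside a countable set, so that this number equals
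$\ell^2+\varrho^2\pi^2/4$ only for $\ell_B=\ell$ and
$\ell_Y=\frac\pi2$. The element $(\delta_0,s_1)$ gives a closed
geodesic of this squared length in $M$. By (\ref{short}) there is none
in $M'$.

The same observation shows that $s_1$ is not conjugate to any $s'_i$.
Since $\chi(s_i)=16\prod_\mu\cos(\alpha_\mu/2)>0$, assertion 4 follows
from Lemma \ref{noneq}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{fivedim}]
Take $m=1$. Choose an integer $J$ such that all irreducible
$\Spin(3)$-submodules of the given modules have dimension at most
$2J+1$. For $q$ divisible by 4 let $\Theta\subset T$ be the set of
elements with
$$
\varphi,\psi\in\frac{2\pi}q\ZZ,\qquad0<\psi<\varphi<\frac\pi2 .
$$
It has $\binom{q/4-1}2$ elements. Their rotation angles satisfy
$0<\beta<\alpha<\pi$. Hence no two of them are conjugate in
${\rm O}(4)$, and $\chi>0$ on $\Theta$.

By (\ref{char}) the character of $E_{a,b}$ on $\Theta$ depends only on
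$b$ and on $a+b$ modulo $q$. For $|b|\le J$ this leaves at most
$(4J+1)q$ functions $\zeta$. Their values lie in the field
$\QQ(e^{2\pi i/q})$, whose degree is $q\prod_{p|q}(1-1/p)$, the product
being over primes. The equations $\sum_{g\in\Theta}c_g\zeta(g)=0$ for
rational unknowns $c_g$ thus amount to at most
$(4J+1)q^2\prod_{p|q}(1-1/p)$ linear conditions over $\QQ$. The product
can be made arbitrarily small. So for suitable $q$ there is a nonzero
integer solution.

The trivial character gives $\sum c_g=0$. Let the $s_i$ be the elements
with $c_g>0$ and the $s'_i$ those with $c_g<0$, each repeated $|c_g|$
times. The Galois automorphism $e^{2\pi i/q}\mapsto e^{2\pi ik/q}$
carries $\zeta(g)$ to $\zeta(g^k)$. Therefore the characters of all
$E_{a,b}$ with $|b|\le J$ are balanced. By Lemma \ref{noneq} the
resulting manifolds $M$ and $M'$ are not representation equivalent.

A natural operator as in the theorem commutes with $F\times\Spin(4)$ on
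$B\times S^3$. By (\ref{branch}) the character of each of its
eigenspaces is a finite sum of products $f\otimes\zeta$, where $f$ is a
character of $F$ and $\zeta$ is the character of some $E_{a,b}$ with
$|b|\le J$. The multiplicities of the eigenvalue on $M$ and on $M'$ are
the averages of this character over the two actions of $H$. They agree
by (\ref{average}).
\end{proof}

\begin{thebibliography}{99}

\bibitem{ab} B.~Ammann, C.~B\"ar, {\it The Dirac operator on
nilmanifolds and collapsing circle bundles}, Ann. Global Anal. Geom. 16
(1998), 221--253.

\bibitem{ber} P.~B\'erard, {\it Transplantation et isospectralit\'e II},
J. London Math. Soc. 48 (1993), 565--576.

\bibitem{bus} P.~Buser, {\it Geometry and Spectra of Compact Riemann
Surfaces}, Birkh\"auser, 1992.

\bibitem{ce} J.~Cheeger, D.~Ebin, {\it Comparison Theorems in
Riemannian Geometry}, North-Holland, 1975.

\bibitem{cdv} Y.~Colin de Verdi\`ere, {\it Spectre du laplacien et
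longueurs des g\'eod\'esiques p\'eriodiques II}, Compositio Math. 27
(1973), 159--184.

\bibitem{con} A.~Connes, {\it A unitary invariant in Riemannian
geometry}, Int. J. Geom. Methods Mod. Phys. 5 (2008), 1215--1242.

\bibitem{dg} D.~DeTurck, C.~Gordon, {\it Isospectral deformations II:
trace formulas, metrics, and potentials}, Comm. Pure Appl. Math. 42
(1989), 1067--1095.

\bibitem{dr} P.~Doyle, J.~P.~Rossetti, {\it Laplace-isospectral
hyperbolic 2-orbifolds are representation-equivalent}, arXiv:1103.4372.

\bibitem{dug} J.~J.~Duistermaat, V.~Guillemin, {\it The spectrum of
positive elliptic operators and periodic bicharacteristics}, Invent.
Math. 29 (1975), 39--79.

\bibitem{eb} P.~Eberlein, {\it Isometry groups of simply connected
manifolds of nonpositive curvature II}, Acta Math. 149 (1982), 41--69.

\bibitem{gor} C.~Gordon, {\it Isospectral closed Riemannian manifolds
which are not locally isometric}, J. Differential Geom. 37 (1993),
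639--649.

\bibitem{gw} C.~Gordon, E.~Wilson, {\it Isospectral deformations of
compact solvmanifolds}, J. Differential Geom. 19 (1984), 241--256.

\bibitem{ht} U.~Haagerup, S.~Thorbj{\o}rnsen, {\it A new application of
random matrices: ${\rm Ext}(C^*_{\rm red}(F_2))$ is not a group}, Ann.
of Math. 162 (2005), 711--775.

\bibitem{kato} T.~Kato, {\it Perturbation Theory for Linear Operators},
Springer, 1966.

\bibitem{kn} S.~Kobayashi, K.~Nomizu, {\it Foundations of Differential
Geometry I}, Interscience, 1963.

\bibitem{kv} I.~Koval, A.~Vig, {\it Silent orbits and cancellations in
the wave trace}, arXiv:2408.09238.

\bibitem{lau} E.~Lauret, {\it Representation equivalent Bieberbach
groups and strongly isospectral flat manifolds}, Canad. Math. Bull. 57
(2014), 357--363.

\bibitem{lmr} E.~Lauret, R.~Miatello, J.~P.~Rossetti, {\it Spectra of
lens spaces from 1-norm spectra of congruence lattices}, Int. Math.
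Res. Not. (2016), 1054--1089.

\bibitem{lm} H.~B.~Lawson, M.-L.~Michelsohn, {\it Spin Geometry},
Princeton University Press, 1989.

\bibitem{mac} G.~Mackey, {\it Unitary representations of group
extensions I}, Acta Math. 99 (1958), 265--311.

\bibitem{mp} R.~Miatello, R.~Podest\'a, {\it The spectrum of twisted
Dirac operators on compact flat manifolds}, Trans. Amer. Math. Soc. 358
(2006), 4569--4603.

\bibitem{mr} R.~Miatello, J.~P.~Rossetti, {\it Length spectra and
$p$-spectra of compact flat manifolds}, J. Geom. Anal. 13 (2003),
631--657.

\bibitem{mil} J.~Milnor, {\it Eigenvalues of the Laplace operator on
certain manifolds}, Proc. Nat. Acad. Sci. USA 51 (1964), 542.

\bibitem{op} H.~Ouyang, H.~Pesce, {\it D\'eformations isospectrales sur
les nilvari\'et\'es de rang deux}, C. R. Acad. Sci. Paris 314 (1992),
621--623.

\bibitem{pe1} H.~Pesce, {\it Vari\'et\'es hyperboliques et elliptiques
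fortement isospectrales}, J. Funct. Anal. 134 (1995), 363--391.

\bibitem{pe3} H.~Pesce, {\it Repr\'esentations relativement
\'equivalentes et vari\'et\'es riemanniennes isospectrales}, Comment.
Math. Helv. 71 (1996), 243--268.

\bibitem{pe2} H.~Pesce, {\it Une r\'eciproque g\'en\'erique du
th\'eor\`eme de Sunada}, Compositio Math. 109 (1997), 357--365.

\bibitem{sch} D.~Schueth, {\it Continuous families of isospectral
metrics on simply connected manifolds}, Ann. of Math. 149 (1999),
287--308.

\bibitem{sun} T.~Sunada, {\it Riemannian coverings and isospectral
manifolds}, Ann. of Math. 121 (1985), 169--186.

\bibitem{sut} C.~Sutton, {\it On the Poisson relation for compact Lie
groups}, arXiv:1606.07426.

\bibitem{wie} N.~Wiegmann, {\it Necessary and sufficient conditions for
unitary similarity}, J. Austral. Math. Soc. 2 (1961), 122--126.

\bibitem{wil} E.~Wilson, {\it Isometry groups on homogeneous
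nilmanifolds}, Geom. Dedicata 12 (1982), 337--346.

\end{thebibliography}

\end{document}
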